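\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\X}{\mathcal X}
\newcommand{\MK}{\mathsf K}
\newcommand{\Ht}{\widetilde H}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\BP}{BP}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sq}{Sq}

\begin{document}

\title{The descent of quadratic forms over function fields of quadrics}
\author{Claude}
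\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be a quadratic form over a field $F$ of characteristic not $2$. We prove Kahn's descent conjecture: an unramified quadratic form over $F(q)$ of dimension less than $\frac12\dim q$ is defined over $F$. The proof rests on a cohomological invariant attached to forms with a gap in their splitting pattern. We also show that, for $3n<2^k$, the splitting pattern decides whether a form is congruent modulo $I^kF$ to a form of dimension at most $n$.
\end{abstract}

\maketitle

\section{Introduction}

A quadratic form $\varphi$ over an extension $K$ of a field $F$ is said to \emph{descend} to $F$ if $\varphi\cong(\varphi_0)_K$ for some form $\varphi_0$ over $F$. For a separable quadratic extension, descent is decided by the Scharlau transfer. Applied to Albert forms, this fact leads to the invariant of degree $3$ which detects the descent of biquaternion algebras \cite{Barry,BCL}.

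Suppose now that $K=F(q)$ is the function field of a projective quadric. A form that descends is \emph{unramified}: its second residues vanish at all points of codimension $1$ of the quadric. This condition is not sufficient, and biquaternion algebras already show it. Let $q$ be the Albert form of a biquaternion division algebra $B$. Then $B_K$ is Brauer equivalent to a quaternion algebra $(a,b)$, and $\varphi=\langle -a,-b,ab\rangle$ is unramified. Since $\Br(F)\to\Br(K)$ is injective, a descent of $\varphi$ would make $B$ Brauer equivalent to a quaternion algebra. So $\varphi$ does not descend. Here $\dim q=2\dim\varphi$.

In \cite{Kahn}, Kahn conjectured that there is no such example with $\dim q>2\dim\varphi$. The conjecture was established for forms $\varphi$ of small dimension by Kahn \cite{Kahn}, Laghribi \cite{Lag}, and Izhboldin and Vishik \cite{IV}; see \cite[Theorem 7.16]{LS}. Scully \cite{Scully} and Lavrenov and Sechin \cite{LS} reduced conjectures of their own to it. To our knowledge, for general $\dim\varphi$ no lower bound on $\dim q$ was known to be sufficient, even when the Witt class of $\varphi$ comes from $F$.

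This paper proves the conjecture. As in \cite{Kahn}, fields have characteristic different from $2$ and forms are nondegenerate.

\begin{thm}\label{main}
Let $q$ be a quadratic form over $F$, and let $\varphi$ be an unramified quadratic form over $F(q)$. If $\dim q>2\dim\varphi$, then $\varphi$ descends to $F$.
\end{thm}

On the way we prove the following criterion. Its case $n=0$ is Knebusch's degree conjecture, settled in \cite{OVV}.

\begin{thm}\label{gap}
Let $k\ge2$ and $0\le 3n<2^k$. A form $\psi$ over $F$ is congruent modulo $I^kF$ to a form of dimension at most $n$ if and only if there is no extension $L/F$ with
\[n<\dim(\psi_L)_{\rm an}\le2^{k-1}.\]
\end{thm}

To a form $\psi$ with such a gap we attach an invariant $\delta_k(\psi)\in H^k(F,\Z/2)$. Subtracting from $\psi$ a representative of this invariant extends the gap up to $2^k$, and over a finitely generated field this process terminates. The invariant is defined in Section \ref{sec:inv}; the difficulty is to show that it exists. In Section \ref{sec:bin} we construct it from a cycle on the square of the quadric of $\psi$. In Section \ref{sec:ext} we show that the rationality of this cycle descends along $F(q)/F$, and this is where Kahn's bound appears. The two theorems are proved in Section \ref{sec:proofs}. The appendix contains a statement on unramified cohomology which serves as a tool.

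Several ideas come from earlier work. The towers of fields in Section \ref{sec:inv} are Merkurjev's, and are also used in \cite{BCL}. The passage from a binary motive to a cohomology class follows Izhboldin and Vishik \cite{IV} and Semenov \cite{Sem}. The use of rank one projectors in Morava $K$-theory, and the return from there to Chow groups, are modelled on \cite{LS}, which builds on Vishik's work on the rationality of cycles \cite{Vis07}.

\section{Quadrics and motivic cohomology}

We write $|\psi|$ for the dimension of the anisotropic part of a form or Witt class $\psi$. The Witt index is $i_W$, and $i_1(\psi)=i_W(\psi_{F(\psi)})$ for anisotropic $\psi$. We put $H^j(F)=H^j(F,\Z/2)$. The map $e_j\colon I^jF\to H^j(F)$ is onto with kernel $I^{j+1}F$ \cite{OVV,VZ2}. We freely use the Arason--Pfister Hauptsatz, the subform theorem and Springer's theorem \cite{EKM}.

Let $F=F_0\subset F_1\subset\cdots$ be the generic splitting tower of $\psi$ \cite{Kne}. The integers $|\psi_L|$, for $L/F$ arbitrary, are exactly the integers $|\psi_{F_j}|$. If $|\psi_L|\le|\psi_{F_j}|$ and $|\psi_{F_j}|\ne0$, then the free compositum $L\cdot F_j$ is purely transcendental over $L$. We also need the following facts, where $\psi$ and $\pi$ are anisotropic.
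\begin{itemize}
\item[(Q1)] If $\dim\psi\le2^j<\dim q$, then $\psi_{F(q)}$ is anisotropic \cite{Hof}.
\item[(Q2)] $i_1(\psi)$ is at most the largest power of $2$ dividing $\dim\psi-i_1(\psi)$ \cite{Kar}.
\item[(Q3)] If $\psi_{F(\pi)}$ is isotropic and $\dim\psi-i_1(\psi)=\dim\pi-i_1(\pi)$, then $\pi_{F(\psi)}$ is isotropic \cite{KM}.
\item[(Q4)] Let $X$ be a quadric of positive dimension. An element of $H^j(F(X))$ or $W(F(X))$ is unramified if its two images over $F(X\times X)$ coincide.
\end{itemize}
For (Q4), take the residue along $D\times X$, where $D$ is a prime divisor of $X$, and note that $F(D)(X)/F(D)$ is purely transcendental.

We write $\Ch=\CH/2$, and a bar denotes extension to an algebraic closure. A class on $\bar W$ is \emph{rational} over $L$ if it comes from $W_L$; by default $L=F$. For a quadric $Q$ of dimension $d$, the group $\Ch(\bar Q)$ has the basis $h^a,l_a$ with $0\le a\le d/2$. Here $h$ is the hyperplane class and $l_a$ is the class of a linear subspace of dimension $a$. The class $l_a$ is rational if and only if the Witt index exceeds $a$ \cite[\S\S68, 72]{EKM}.

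Motivic cohomology $H^{a,b}$ and the stable category of motives $\DM(F)$ have coefficients in $\Z/2$. We write $\one$ for the unit motive and $M\{j\}=M(j)[2j]$. Purely inseparable extensions have odd degree, so we may pass to perfect closures whenever convenient. Let $\tau\in H^{0,1}(F)$ be the generator and $\rho\in H^{1,1}(F)$ the class of $-1$.

We use the Steenrod operations $P^c$, of bidegree $(2c,c)$, and the Milnor operations $Q_i$, of bidegree $(2^{i+1}-1,2^i-1)$ \cite{VRPO,HKO}. The $Q_i$ commute and have square zero. The Cartan formula says that $Q_i(xy)+Q_i(x)y+xQ_i(y)$ is a sum of terms $\rho^cQ'(x)Q''(y)$, where $Q'$ and $Q''$ are nonempty products of $Q_0,\dots,Q_{i-1}$ \cite[\S13]{VRPO}. Modulo $\rho$ and $\tau$, the dual Steenrod algebra is given by Milnor's formulas \cite[\S12]{VRPO}, so we have Milnor's relation
\begin{equation}\label{milnor}
P^cQ_i+Q_iP^c\equiv Q_{i+1}P^{c-2^i}\pmod{\rho,\tau}.
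\end{equation}

Let $X$ be a smooth projective variety, $\X$ its \v Cech simplicial scheme, and $T$ the cone of $\X_+\to(\operatorname{Spec}F)_+$. These objects depend only on the class of fields over which $X$ has a point. We have $X_+\wedge T\simeq *$, and $T\simeq *$ if $X(F)\neq\emptyset$. By the Beilinson--Lichtenbaum theorem \cite{VZ2}, $H^{a,b}(\X)=H^{a,b}(F)$ for $a\le b$. Therefore
\begin{equation}\label{reduced}
\Ht^{a+1,b}(T)=H^{a,b}(\X)\ \text{ if }a>b,\qquad \Ht^{a+1,b}(T)=0\ \text{ if }a\le b.
\end{equation}
The same theorem gives an exact sequence, where $\mathcal H^j$ is the Zariski sheaf of \'etale cohomology:
\begin{equation}\label{exact}
0\to H^{j,j-1}(\X)\to H^j(F)\to H^0(\X,\mathcal H^j)\to H^{j+1,j-1}(\X).
\end{equation}

\begin{lem}\label{cech}
\begin{enumerate}
\item Let $C\in\DM(F)$. If $C_L=0$ whenever $X(L)\ne\emptyset$, then $C\otimes M(\X)=0$.
\item The group $\Hom(\one,M(\X)(b)[a])$ vanishes if $a>b$ or $a>2b$. If $a=2b$, it is a quotient of $\Ch_{-b}(X)$.
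\end{enumerate}
\end{lem}

\begin{proof}
The motive $M(\X)$ is filtered with quotients $M(X^{j+1})[j]$, $j\ge0$. In (1), the coniveau spectral sequence gives $\Hom(M(Y\times X)(b)[a],C)=0$ for all smooth $Y$. Hence $C\otimes M(X)=0$ by duality. In (2), the $j$th quotient contributes $H^{a+j+2g,b+g}(X^{j+1})$, where $g=\dim X^{j+1}$. This group vanishes if $a+j>b$ or $a+j>2b$.
\end{proof}

Since $T\wedge T\simeq T$, the spectrum $A=T\wedge H\Z/2$ is a commutative ring spectrum. Its coefficient ring $A^{*,*}$ acts on $\Ht^{*,*}(T)$, extending the action of $H^{*,*}(F)$. The Steenrod operations act on $A$ through $H\Z/2$, and the Cartan formula holds for these products. There is an exact sequence
\begin{equation}\label{Aseq}
H^{a,b}(F)\to A^{a,b}\to\Hom(\one,M(\X)(b)[a+1])\to H^{a+1,b}(F).
\end{equation}
Lemma \ref{cech}(2) then gives
\begin{equation}\label{Avan}
A^{0,0}=\F_2/\deg\Ch_0(X),\qquad A^{a,b}=0\ \text{ if }a\ge2b\text{ and }(a,b)\ne(0,0).
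\end{equation}
The next two lemmas are a form of Voevodsky's theorem on Margolis homology \cite[\S3]{VZ2}. Elements of this kind appear in \cite{Vis22}.

\begin{lem}\label{theta}
Suppose that $X$ is the quadric of a form $q$. There are elements $\theta_j\in A^{1-2j,1-j}$, for $0\le j<\dim q$, such that $Q_i\theta_j=1$ if $j=2^i$ and $Q_i\theta_j=0$ otherwise. Moreover $\tau=\rho\theta_1$ in $A^{0,1}$.
\end{lem}

\begin{proof}
Let $\PP$ be the ambient projective space and $U=\PP\setminus X$. The affine quadric $q=1$ is a $\mu_2$-torsor over $U$. Its class $u\in H^{1,1}(U)$ satisfies $u^2=\tau h+\rho u$ and $Q_iu=h^{2^i}$ \cite[\S\S6, 12, 13]{VRPO}. We have $A^{*,*}(X)=0$ by duality. So the Gysin sequence gives
\[A^{*,*}(U)=A^{*,*}(\PP)=A^{*,*}[h]/(h^{\dim q}).\]
Write $u=\sum\theta_jh^j$ in this ring. The $Q_i$ kill the powers of $h$, so $Q_iu=\sum Q_i(\theta_j)h^j$. Also $u^2=\sum\theta_j^2h^{2j}$. Both claims follow by comparing coefficients.
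\end{proof}

\begin{lem}\label{contract}
Let $X$ be any smooth projective variety, and let $\eta_0,\dots,\eta_m\in A^{*,*}$ satisfy $Q_j\eta_j=1$ and $Q_i\eta_j=0$ for $i<j$. If $z\in\Ht^{*,*}(T)$ is killed by every $\eta_j$, then
\[\eta_0\cdots\eta_m\,Q_m\cdots Q_0\,z=z.\]
\end{lem}

\begin{proof}
By the Cartan formula, multiplication by $\eta_j$ commutes with $Q_i$ for $i<j$, and $Q_j\circ\eta_j+\eta_j\circ Q_j=\mathrm{id}$. Hence $\eta_jQ_j\cdots Q_0z=Q_{j-1}\cdots Q_0z$.
\end{proof}

\section{An invariant for forms with a gap in their splitting pattern}\label{sec:inv}

Let $k\ge1$. We call a field $L$ \emph{$k$-closed} if every form of dimension $>2^k$ over $L$ is isotropic. In that case $I^{k+1}L=0$. Every element of $I^kL$ is then the class of a $k$-fold Pfister form $\pi$, and $a\pi\cong\pi$ for all $a\in L^\times$.

A \emph{$k$-closure} of $F$ is a $k$-closed field obtained from $F$ by a well-ordered tower, in which each step is the function field of a form of dimension $>2^k$ and unions are taken at limits. Such a field always exists. By (Q1), anisotropic forms of dimension $\le2^k$ stay anisotropic over it. By Theorem \ref{unram}, no nonzero element of $H^k(F)$ dies in it.

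\begin{defn}
Let $n\le2^k$. A class $\psi\in W(F)$ is \emph{$(k,n)$-small} if $|\psi_L|\le n$ for every $k$-closed extension $L/F$.
\end{defn}

\begin{lem}\label{small}
\begin{enumerate}
\item $\psi$ is $(k,n)$-small if and only if no extension $L/F$ satisfies $n<|\psi_L|\le2^k$.
\item This property depends only on $\psi$ modulo $I^{k+1}F$.
\item If $\dim q>2^k$ and $\psi_{F(q)}$ is $(k,n)$-small, then so is $\psi$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), pass to a $k$-closure of $L$. Part (2) is clear. For (3), let $L$ be $k$-closed. Then $L(q)/L$ is purely transcendental, so $|\psi_{L(q)}|=|\psi_L|\le2^k$, and (1) applies.
\end{proof}

From now on $k\ge2$, $0\le n<2^{k-1}$, and $w=2^{k-1}-1$.

\begin{defn}
Let $\psi$ be $(k-1,n)$-small. We say that $\delta_k(\psi)$ \emph{exists} if $\psi-y$ is $(k,n)$-small for some $y\in I^kF$. We then put $\delta_k(\psi)=e_k(y)\in H^k(F)$.
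\end{defn}

If $y'$ is another choice, then $|y-y'|\le2n<2^k$ over a $k$-closure. So $y=y'$ there, and $e_k(y)=e_k(y')$ over $F$. Thus $\delta_k(\psi)$ is well defined and commutes with field extensions. By Lemma \ref{small}(1) and (2), neither its existence nor its value depends on the choice of $n<2^{k-1}$ for which $\psi$ is $(k-1,n)$-small.

\begin{prop}\label{large}
Let $\psi$ be $(k-1,n)$-small and $\dim q>2^k$. If $\delta_k(\psi_{F(q)})$ exists, then so does $\delta_k(\psi)$.
\end{prop}

\begin{proof}
By uniqueness and (Q4), $\delta_k(\psi_{F(q)})$ is unramified. By Theorem \ref{unram} it is the image of $e_k(y)$ for some $y\in I^kF$. Apply Lemma \ref{small}(2) and (3) to $\psi-y$.
\end{proof}

It remains to understand forms of dimension at most $2^k$.

\begin{lem}\label{jump}
Let $\psi$ be anisotropic and $(k-1,n)$-small, with $n<\dim\psi\le2^k$. Let $E$ be the first field of its generic splitting tower with $|\psi_E|\le n$, and let $E_0$ be the preceding one. Then $|\psi_{E_0}|+|\psi_E|=2^k$.
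\end{lem}

\begin{proof}
Write $|\psi_{E_0}|=m+i$ and $|\psi_E|=m-i$. Then $m-i<2^{k-1}<m+i$. Let $2^c$ be the largest power of $2$ dividing $m$. Since $m<2^k$, it also divides $2^{k-1}$. By (Q2), $|m-2^{k-1}|<i\le2^c$. Hence $m=2^{k-1}$.
\end{proof}

\begin{prop}\label{criterion}
Let $\psi$ be $(k-1,n)$-small and $\beta\in H^k(F)$. Suppose that, for every extension $L/F$, we have $\beta_L=0$ if and only if $|\psi_L|\le n$. Then $\delta_k(\psi)$ exists and equals $\beta$.
\end{prop}

\begin{proof}
Let $L$ be $k$-closed, and write $\beta_L=e_k(\pi)$ with $\pi$ a Pfister form. We must show that $\chi=\psi_L-\pi$ satisfies $|\chi|\le n$.

Suppose not. The class $\chi$ is $(k-1,n)$-small, so Lemma \ref{jump} gives an extension $L_0/L$ over which its anisotropic part $\chi_0$ satisfies
\[2^k-n\le\dim\chi_0\le 2^k,\qquad\dim\chi_0-i_1(\chi_0)=2^{k-1}.\]
Over any field which splits $\pi$ we have $|\chi|=|\psi|\le n$. So $\pi_{L_0}$ is anisotropic, and $\chi_0$ is isotropic over $L_0(\pi)$. By (Q3) and the subform theorem, $\chi_0$ is similar to a subform of $\pi_{L_0}$. Over a $k$-closure of $L_0$ it is a subform of $-\pi$, so there $|\psi|=|\chi_0+\pi|\le n$. But $\pi$ is still anisotropic over that field, which contradicts the hypothesis.
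\end{proof}

\begin{rem}\label{reduce}
We call a pair $(\psi,n)$ \emph{reduced} if it is as in Lemma \ref{jump} and $|\psi_E|=n\ge1$. In proving that $\delta_k(\psi)$ exists, we may assume that $(\psi,n)$ is reduced, at the cost of extending $F$ and lowering $n$.

Indeed, Proposition \ref{large} lets us climb the generic splitting tower until $|\psi|\le2^k$. If $|\psi|\le n$, take $y=0$. Otherwise replace $\psi$ by its anisotropic part and $n$ by $|\psi_E|$. If now $n=0$, then $\psi$ has dimension $2^k$ and is split by its function field. It is then similar to a Pfister form, and we take $y=\psi$.
\end{rem}

\begin{notation}\label{not}
Let $\psi$ be a form, possibly isotropic, of dimension $2^k-n+2s$ with $0\le2s\le n$. Let $Q$ be its quadric. We put
\[t=2^{k-1}-n,\qquad r=s+t,\qquad d=\dim Q=2r+n-2=2w-n+2s.\]
Thus $|\psi_L|\le n$ means $i_W(\psi_L)\ge r$, and $l_{r-1}$ has codimension $w+s$. We define
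\[\zeta=h^s\times l_{r-1}+l_{r-1}\times h^s\in\Ch^{w+2s}(\bar Q\times\bar Q).\]
\end{notation}

By Lemma \ref{jump}, this notation applies to a reduced pair. Its Witt indices over $E_0$ and $E$ are $s$ and $r$, and no value strictly between them occurs over any field.

The following fact is known (compare \cite{IV}). With $n=0$ it applies to Pfister forms.

\begin{lem}\label{szero}
In Notation \ref{not}, suppose that $s=0$, $3n<2^k$, $\psi$ is anisotropic, and $|\psi_{F(\psi)}|=n$. Then $\zeta$ is rational.
\end{lem}

\begin{proof}
Since $l_{r-1}$ is rational over $F(Q)$, some rational cycle $\alpha\in\Ch^w(\bar Q\times\bar Q)$ contains $1\times l_{r-1}$. We remove from $\alpha$ the rational terms $h^a\times h^b$. The remaining terms are among $h^a\times l_{r-1+a}$ and their transposes, with $0\le a\le n/2<r$.

Suppose that one of them with $a\ge1$ occurs. Pairing with $l_a$, which is rational over $F(Q)$, shows that $l_{r-1+a}$ is rational over $F(Q)$. This is false. Also $\alpha\ne1\times l_{r-1}$, because $\psi$ is anisotropic. So $\alpha=\zeta$.
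\end{proof}

\section{Binary motives and the existence of the invariant}\label{sec:bin}

The goal of this section is the following proposition.

\begin{prop}\label{binary}
Let $(\psi,n)$ be reduced. If $\zeta$ is rational, then $\delta_k(\psi)$ exists.
\end{prop}

\begin{proof}
Let $G$ be the variety of totally isotropic subspaces of dimension $r$ of $\psi$, and let $\X$, $T$ and $A$ be the objects attached to $G$. We have $G(L)\ne\emptyset$ if and only if $|\psi_L|\le n$. Otherwise $G_L$ has no zero-cycle of odd degree. We construct a class $\beta$ as in Proposition \ref{criterion}.

\medskip\noindent\textbf{Step 1: an exact triangle.}
The cycle
\[p=\zeta\cdot(1\times h^{t-1})=h^s\times l_s+l_{r-1}\times h^{r-1}\]
is a rational projector. By Rost's nilpotence theorem for quadrics \cite[\S92]{EKM}, it defines a summand $N$ of $M(Q)$. Put $R=N\{-s\}$. The classes $h^{r-1}$ and $h^s$ give morphisms
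\[\one\{w\}\xrightarrow{\ \iota\ }R\xrightarrow{\ \epsilon\ }\one\]
with zero composite. Over any $L$ with $G(L)\neq\emptyset$, they form a split exact sequence.

We claim that $R_L\otimes M(T_L)=0$ for all $L$, and argue by descending induction on $j=i_W(\psi_L)$. If $j\ge r$, then $T_L\simeq*$. Otherwise $j\le s$. Let $Q'$ be the quadric of $(\psi_L)_{\rm an}$ and $\X'$ its \v Cech scheme. Over $\bar L$, the projector $p$ factors through the summand $M(Q')\{j\}$ of $M(Q_L)$. By nilpotence, $N_L$ is isomorphic to a summand of $M(Q')\{j\}$. Hence
\[R_L\otimes M(T_L)\cong R_L\otimes M(T_L)\otimes M(\X'),\]
and this vanishes by induction and Lemma \ref{cech}(1).

So $R\otimes M(\X)=R$. Applying Lemma \ref{cech}(1) to the cone of the map from $\one\{w\}$ to the fibre of $\epsilon$, we get an exact triangle
\begin{equation}\label{triangle}
M(\X)\{w\}\to R\to M(\X)\to M(\X)\{w\}[1].
\end{equation}
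Its last arrow is multiplication by a class $\mu\in H^{2w+1,w}(\X)$.

The transpose of $p$ gives in the same way a triangle for $R'=R^\vee\{w\}$. Since $H^{a,b}(R)=\Hom(\one,R'(b-w)[a-2w])$, Lemma \ref{cech}(2) shows that $H^{a,b}(R)=0$ for $a-b>w$. By \eqref{triangle},
\begin{equation}\label{divisible}
H^{a,b}(\X)=\mu\cdot H^{a-2w-1,b-w}(\X)\qquad\text{if }a-b>w.
\end{equation}

\medskip\noindent\textbf{Step 2: inverses to the Milnor operations.}
By \eqref{Aseq}, the composite $\one\{w\}\to R\to M(\X)$ defines an element $\theta\in A^{-2w-1,-w}$.

If $G(L)=\emptyset$, then $\theta_L\neq0$ and $\mu_L\ne0$. Indeed, if $\theta_L=0$, then $\iota$ lifts to $M(\X_L)\{w\}$. If $\mu_L=0$, we can compose $\iota$ with a retraction $R_L\to M(\X_L)\{w\}$. In both cases we get a map $\one\to M(\X_L)$ which is nonzero over $\bar L$. By Lemma \ref{cech}(2), it comes from a zero-cycle of odd degree on $G_L$, which is impossible.

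Next we show that $Q_{k-1}\theta=1$ in $A^{0,0}=\F_2$. By \eqref{Avan}, this can be checked over $E_0$. There the anisotropic part of $\psi$ has dimension $2^{k-1}+t$ and first Witt index $t$. So a subform of it of dimension $2^{k-1}+1$ is isotropic exactly over the fields where $G$ has a point, and $\X_{E_0}$ is the \v Cech scheme of a quadric of dimension $w$. By Lemma \ref{cech}(2), $A^{-2w-1,-w}$ has at most two elements over $E_0$. Hence $\theta_{E_0}$ is the element $\theta_{2^{k-1}}$ of Lemma \ref{theta}, and the claim follows.

For $0\le j\le k-1$, put
\[\eta_j=P^{2^{k-1}-2^j}\theta\in A^{1-2^{j+1},\,1-2^j}.\]
By \eqref{Avan}, $Q_i\eta_j=0$ for $i\neq j$. In particular $Q_j\theta=0$ for $j<k-1$. So \eqref{milnor} gives $Q_j\eta_j\equiv Q_{j+1}\eta_{j+1}$ modulo $\rho A^{-1,-1}+\tau A^{0,-1}$, and this group is zero by \eqref{Avan}. Thus $Q_j\eta_j=1$ for all $j$.

\medskip\noindent\textbf{Step 3: the cohomology class.}
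Using the identification \eqref{reduced}, put
\[\gamma=\eta_0\cdots\eta_{k-2}\,\mu\in H^{k,k-1}(\X).\]
Let $\beta\in H^k(F)$ be its image under the injection in \eqref{exact}. If $G(L)\ne\emptyset$, then $\beta_L=0$.

Suppose that $G(L)=\emptyset$. Since $\mu_L\neq0$, there are nonzero classes $z\in H^{a,b}(\X_L)$ with $a>b$. Choose one with $a-b$ minimal. Multiplication by $\eta_j$ lowers $a-b$ by $2^j$, so it kills $z$. Put $y=Q_{k-2}\cdots Q_0z$. By Lemma \ref{contract}, $\eta_0\cdots\eta_{k-2}\,y=z$.

The degree of $y$ exceeds its weight by $a-b+w$. By \eqref{divisible}, $y=\mu x$ for a nonzero class $x$ whose degree exceeds its weight by $a-b-1$. Minimality forces $a-b-1=0$, so $x$ comes from $H^{*,*}(L)$. Then $z=x\gamma_L$, and therefore $\beta_L\ne0$. Proposition \ref{criterion} now applies.
\end{proof}

\section{The behavior under function field extensions}\label{sec:ext}

In this section $\psi$ is any form as in Notation \ref{not}, with $n\ge1$. Since $w$ is odd and $2s\le n\le w$, we have $2s<w$. We prove the following.

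\begin{prop}\label{descent}
Let $q$ be a form with $\dim q>\max(2n,2^{k-1})$. Suppose that some extension $E/F$ satisfies
\[|\psi_E|\le n\qquad\text{and}\qquad|q_E|>2^k-\dim q.\]
If $\zeta$ is rational over $F(q)$, then it is rational over $F$.
\end{prop}

When $\dim q>2^k$ one can take $E=\bar F$. In characteristic $0$, that case is essentially contained in \cite{LS}. The point is to reach $\dim q>2n$.

We use the algebraic Brown--Peterson theory $\BP^*$ at the prime $2$; see \cite{LM} in characteristic $0$ and \cite{Hoy,LT} in general. It is an oriented cohomology theory with coefficient ring $\Z_{(2)}[v_1,v_2,\dots]$, where $v_j$ has dimension $2^j-1$. We put $v_0=2$ and $v=v_{k-1}$. The class of a quadric of dimension $w$ is an odd multiple of $v$ modulo decomposable elements. We need two properties, for $W$ smooth and irreducible.
\begin{itemize}
\item[(B1)] $\BP^*(W)/(v_1,v_2,\dots)=\CH^*(W)_{(2)}$, and $\BP^j(W)=0$ for $j>\dim W$. So lifts of generators of the Chow groups generate $\BP^*(W)$. In particular, $\BP^*(W)$ is generated by $1$ and elements of positive degree, and the maps $\BP^*(W\times X)\to\BP^*(W_{F(X)})$ are onto.
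\item[(B2)] There is a natural ring homomorphism $S=\sum_{j\ge0}S^j$, with $S^j\colon\BP^c(W)\to\CH^{c+j}(W)_{(2)}$ and $S^0$ the projection, which lifts the total Steenrod operation. So $S^j(x)$ is divisible by $2$ when $j>c$. In particular every $S(v_j)$ is even. Moreover $S(v)\equiv2\pmod4$.
\end{itemize}
The map $S$ is the Chow trace of the Landweber--Novikov operation attached to the series $x+x^2$. The last congruence holds because a quadric of dimension $w$, with tangent bundle $\mathcal T$, has $\deg c_w(-\mathcal T)\equiv2\binom{2w+1}{w}\equiv2\pmod4$.

Let $\MK(W)=\BP^*(W)\otimes\F_2$, where $v\mapsto1$ and $v_j\mapsto0$ for $j\ne k-1$. This is a Morava $K$-theory, graded by $\Z/w$. In this theory a quadric of dimension $w$ has class $1$, and a quadric of smaller dimension has class $0$.

The classes $h^a,l_a$ form a basis of $\BP^*(\bar Q)$ and of $M=\MK(\bar Q)$, and the K\"unneth formula holds. We write $\langle\,,\rangle$ for the intersection pairing. For $s\le j\le r-1$, put $j'=r-1+s-j$. The component $M^j$ has the basis $h^j,l_{j'}$, and
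\[\langle h^j,h^{j'}\rangle=\langle h^j,l_j\rangle=\langle l_{j'},h^{j'}\rangle=1,\qquad\langle l_{j'},l_j\rangle=0.\]
So the pairing is nondegenerate on $B=M^s\oplus\dots\oplus M^{r-1}$, and $B$ is orthogonal to the other components for reasons of degree. We put
\[\ell=h^s+v\,l_{r-1}\in\BP^s(\bar Q),\]
and use the same letter for its image in $M^s$. For $x=\sum m'\times m''$, let $x_\sharp$ be the endomorphism
\[m\mapsto\sum\langle m'',h^{t-1}m\rangle\,m'.\]
In $M$ we have $\langle\ell,h^{t-1}\ell\rangle=1$. Thus $(\ell\times\ell)_\sharp$ is a projector of rank one.

\begin{lem}\label{morava}
The cycle $\zeta$ is rational if and only if $\ell\times\ell\in\MK(\bar Q\times\bar Q)$ is rational.
\end{lem}

\begin{proof}
Suppose that $\zeta$ is rational. Lift it to a rational $x\in M\otimes M$ of degree $2s$, equal to $\zeta$ plus terms of higher codimension. The map $x_\sharp$ preserves the grading and the filtration by codimension. On the associated graded group it induces the projector onto the span of $h^s$ and $l_{r-1}$. So a power of $x_\sharp$ is the projector of $M$ onto $M^s$. Applying it to both factors of $x$, we get a rational class $\zeta+c\,l_{r-1}\times l_{r-1}$ with $c\in\F_2$. If $c=1$, adding $h^s\times h^s$ gives $\ell\times\ell$. If $c=0$, pairing one factor with $h^{r-1}$ shows that $\ell$ itself is rational.

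Conversely, suppose that $\ell\times\ell$ is rational. Let $I$ be the ideal generated by all $v_j$ with $j\geq0$, and $J$ the ideal generated by those with $j\ne k-1$. By (B1), and since $2s<w$, there is $f\in\BP^{2s}(Q\times Q)$ with $\bar f\equiv\ell\times\ell\pmod J$. Put
\[g=(f_\sharp\otimes1)(f)\in\BP^{2s-w}(Q\times Q).\]
Then
\[\bar g=u\,\ell\times\ell+m_1\times\ell+\ell\times m_2+\varepsilon.\]
Here $u=\langle\ell,h^{t-1}\ell\rangle\equiv v\pmod{I^2}$, the classes $m_1,m_2\in\BP^{s-w}(\bar Q)$ have coefficients in $J$, and $\varepsilon$ has coefficients in $J^2$.

Call a homogeneous coefficient \emph{negligible} if it lies in $I^3$ or has dimension $>2w$. By (B2), terms with such coefficients contribute multiples of $8$ to $S^{2w}$. Each generator of $J$ has dimension $\le(w-1)/2$ or $>2w$. The coefficients of $m_i$ have dimension at least $w-s>w/2$, so they are negligible or lie in $IJ$. The coefficient of any $l_a$ in $m_i$ has dimension at least
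\[w-s+d/2=2w-n/2>w+(w-1)/2,\]
so it is negligible. Therefore, after subtracting from $g$ a combination of classes $h^a\times h^b$, we have
\[\bar g\equiv v^2\zeta+\varepsilon\quad\text{modulo negligible terms.}\]

Up to a $2$-local unit, a term of $\varepsilon$ which is not negligible has the form $v_iv_jb$, where $i,j\le k-2$ and $b$ is a basis element. Then $c=\dim(v_iv_j)<w$, and $b$ has codimension $2s-w+c<w<2w-c$. So $S^{2w}(v_iv_jb)=S(v_i)S(v_j)S^{2w-c}(b)$ is divisible by $8$. It follows that
\[S^{2w}(\bar g)\equiv4\zeta\pmod8.\]

On the other hand, $g$ has negative degree, so $g=\sum_{j\ge1}v_jg_j$ by (B1). The terms with $j\ge k$ are killed by $S^{2w}$. For $j<k$ we have $\deg g_j\le2s<2w-\dim v_j$, so $S^{2w}(v_jg_j)$ is divisible by $4$. Thus $S^{2w}(g)=4\alpha$ for some $\alpha\in\CH(Q\times Q)_{(2)}$. Since $\CH(\bar Q\times\bar Q)$ is torsion free, $\bar\alpha\equiv\zeta\pmod2$.
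\end{proof}

\begin{proof}[Proof of Proposition \ref{descent}]
Let $X$ be the quadric of $q$, and let $Y\subset X$ be a smooth subquadric of dimension $w$. The ring $\Lambda=\MK(\bar X)$ is finite and local, with residue field $\F_2$. Let $\Lambda_0\subset\Lambda$ be the subring of classes whose restriction to $\bar Y$ is a polynomial in $h$. For $\xi\in\Lambda_0$, the degree of $\xi|_{\bar Y}$ equals the residue of $\xi$ in $\F_2$. This follows from the values of the classes of quadrics in $\MK$.

\smallskip\noindent\emph{Claim: $\Lambda_0$ contains $\Lambda^c$ for $1\le c\le n-1$, and all classes rational over $E$.}

Let $1\le c\le w$. Basis elements of codimension $>w$ vanish on $\bar Y$. So $\xi\in\Lambda^c$ lies in $\Lambda_0$ unless it involves the class of a linear subspace of codimension $c$. There is no such subspace if $c\le n-1$, because $\dim X>2n-2$. Now let $\xi$ be rational over $E$. By (B1), up to a constant it comes from $\BP^c(X_E)$. If it involved that class, the corresponding element of $\Ch^c(\bar X)$ would be rational over $E$. Then $i_W(q_E)\ge\dim X-w+1=\dim q-2^{k-1}$, that is, $|q_E|\le2^k-\dim q$. This contradicts the hypothesis and proves the claim.
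\smallskip

By Lemma \ref{morava} and (B1), there is an $F$-rational class
\[x\in\MK^{2s}(\bar Q\times\bar Q\times\bar X)\subset M\otimes M\otimes\Lambda\]
whose residue is $\ell\times\ell$. It defines a $\Lambda$-linear endomorphism $x_\sharp$ of $M\otimes\Lambda$ which preserves degrees. Some power $e$ of $x_\sharp$ is idempotent, and its residue is $(\ell\times\ell)_\sharp$. So the image of $e$ is free of rank one, with generator $\tilde\ell=e(\ell)$ of degree $s$. Hence
\[x'=(e\otimes e)(x)=\lambda\,\tilde\ell\otimes\tilde\ell\quad\text{for some }\lambda\in\Lambda.\]
The class $x'$ is $F$-rational, and its residue is $\ell\times\ell$.

We show that all coordinates of $x'$ lie in $\Lambda_0$. Since $i_W(\psi_E)\ge r$, the elements of $B$ are rational over $E$. So $\tilde\ell$ is rational over $E$. Its coordinates along $B$ are obtained by pairing with elements of $B$, so they are rational over $E$ as well. Its other coordinates are along the components $M^j$ with $r\le j\le s+w-1$. They have degree $s+w-j$, which lies between $1$ and $n-1$. By the claim, $\tilde\ell\in M\otimes\Lambda_0$.

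The element $\kappa=\langle\tilde\ell,h^{t-1}\ell\rangle$ is a unit of the finite ring $\Lambda$. Both $\kappa$ and $\lambda\kappa^2$ are rational over $E$, the latter being obtained by pairing both factors of $x'$ with $h^{t-1}\ell$. So $\lambda$ is rational over $E$, and $\lambda\in\Lambda_0$.

Thus $x'\in M\otimes M\otimes\Lambda_0$. Restrict $x'$ to $Q\times Q\times Y$ and push it forward to $Q\times Q$. The result is $F$-rational and equals the residue $\ell\times\ell$. By Lemma \ref{morava}, $\zeta$ is rational.
\end{proof}

\section{The descent theorem}\label{sec:proofs}

We first treat the case of a wide gap.

\begin{prop}\label{wide}
If $3n<2^k$ and $\psi$ is $(k-1,n)$-small, then $\delta_k(\psi)$ exists.
\end{prop}

\begin{proof}
By Remark \ref{reduce}, we may assume that $(\psi,n)$ is reduced. By Proposition \ref{binary}, it suffices to show that $\zeta$ is rational. We use induction on $s$. The case $s=0$ is Lemma \ref{szero}.

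Let $s>0$ and $i=i_1(\psi)$. The form $\psi_1=(\psi_{F(\psi)})_{\rm an}$ gives a reduced pair $(\psi_1,n)$, with $s$ and $r$ replaced by $s-i$ and $r-i$. The standard correspondence from its quadric to $Q_{F(\psi)}$ sends $h^a$ to $h^{a+i}$ and $l_a$ to $l_{a+i}$ \cite[\S72]{EKM}. By induction, $\zeta$ is rational over $F(\psi)$. Now Proposition \ref{descent} applies with $q=\psi$ and with $E$ as in Lemma \ref{jump}, because
\[\dim\psi>2^k-n>\max(2n,2^{k-1}),\qquad|\psi_E|=n>n-2s=2^k-\dim\psi.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
By Lemma \ref{small}, the condition means that $\psi$ is $(k-1,n)$-small, and it is necessary.

Conversely, assume that it holds. It is a condition on the Witt index of $\psi$ over the function field of one variety of totally isotropic subspaces. So it already holds over some finitely generated subfield, and we may assume that $F$ is finitely generated.

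Put $\psi_{k-1}=\psi$. For $j\ge k$, Proposition \ref{wide} gives inductively $(j,n)$-small classes $\psi_j$ with
\[\psi_j\equiv\psi_{j-1}\pmod{I^jF}.\]
Choose $j_0\ge k$ with $I^{j_0}F(\sqrt{-1})=0$. For $j\ge j_0$, the group $I^jF$ is torsion free and $I^{j+1}F=2I^jF$ \cite[\S35]{EKM}. Therefore the total signature identifies $I^jF$ with the group of continuous $2^j\Z$-valued functions on the space of orderings of $F$, which may be empty.

Let $j\ge j_0$. Over a real closure of $F$, the class $\psi_j$ is congruent modulo $I^{j+1}$ to a definite form of dimension at most $2^j$. By Lemma \ref{small}, this dimension is at most $n$. So, after changing $\psi_j$ by an element of $I^{j+1}F$, we may assume that all its signatures lie in $[-n,n]$.

Now $\psi_{j+1}-\psi_j$ lies in $I^{j+1}F$, and its signatures are at most $2n<2^{j+1}$ in absolute value. Hence it is zero. Thus $\psi_{j_0}$ is $(j,n)$-small for every $j\ge j_0$. Taking $2^j\ge|\psi_{j_0}|$, we get $|\psi_{j_0}|\le n$. Since $\psi_{j_0}\equiv\psi\pmod{I^kF}$, the theorem follows.
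\end{proof}

To reach the bound in Theorem \ref{main}, we extend Proposition \ref{large} to smaller quadrics.

\begin{prop}\label{narrow}
Let $\psi$ be $(k-1,n)$-small, and let $\max(2n,2^{k-1})<\dim q\le2^k$. If $\delta_k(\psi_{F(q)})$ exists, then so does $\delta_k(\psi)$.
\end{prop}

\begin{proof}
The hypotheses are preserved by the reductions in Remark \ref{reduce}. So we assume that $(\psi,n)$ is reduced, with $E_0\subset E$ as in Lemma \ref{jump}. By Proposition \ref{wide}, we may also assume that $3n>2^k$. Put $K=F(q)$.

(a) We show that $\zeta$ is rational over $K$. Over a $k$-closure $K'$ of $K$, there is a $k$-fold Pfister form $\pi'$ with $|\psi-\pi'|\le n$. If $\pi'$ is hyperbolic, then $l_{r-1}$ and $\zeta$ are rational over $K'$.

Suppose that $\pi'$ is anisotropic. The form $\psi\perp-\pi'$ has Witt index at least $2^k-n+s$. So $\psi_{K'}$ and $\pi'$ have a common subform $\nu$ of that dimension. It has codimension $s$ in $\psi$ and $n-s$ in $\pi'$. By Lemma \ref{szero}, the cycle $1\times l_w+l_w\times1$ on the square of the quadric of $\pi'$ is rational. Pull it back to the square of the quadric of $\nu$, and push it forward to $Q\times Q$. Since $w-(n-s)=r-1$, the result is $\zeta$.

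So $\zeta$ is rational over $K'$. Consider the first field in the tower from $K$ to $K'$ over which it is rational. This is not a limit step. By Proposition \ref{descent}, applied to a form of dimension $>2^k$, it is not a successor step either. Hence it is $K$.

(b) Put $n'=2^k-\dim q$. If $q$ is isotropic, then $K/F$ is purely transcendental, so $\zeta$ is rational over $F$. If $|q_E|>n'$, the same holds by Proposition \ref{descent}. In both cases Proposition \ref{binary} finishes the proof.

(c) Suppose that $q$ is anisotropic and $|q_E|\le n'$. If $L/F$ is $(k-1)$-closed, then $L\cdot E$ is purely transcendental over $L$, so $|q_L|\le n'$. Thus $q$ is $(k-1,n')$-small. Also $3n'<3\cdot2^k-6n<2^k$. By Theorem \ref{gap}, $q$ is a subform of a form in $I^kF$ of dimension at most $2^k$. This form is not hyperbolic, because $q$ is anisotropic of dimension $>2^{k-1}$. So $q$ is a neighbour of an anisotropic $k$-fold Pfister form $\pi$. Since $q_E$ is isotropic, $\pi_E$ is hyperbolic.

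Consider the step $F_j\subset F_{j+1}\subset E$ of the generic splitting tower of $\psi$ at which $\pi$ becomes hyperbolic. By the subform theorem, $(\psi_{F_j})_{\rm an}$ is a neighbour of $\pi_{F_j}$. So $|\psi|<2^{k-1}$ over every extension of $F_j$ which splits $\pi$. It follows that $F_j=E_0$ and $|\psi_{E_0(\pi)}|\le n$.

We claim that $|\psi_K|\le n$. Suppose not. The extension $E(q)/E$ is purely transcendental, so the value $n$ occurs in the splitting pattern of $\psi_K$. By Lemma \ref{jump}, some extension $L/K$ has $|\psi_L|=2^k-n$. Since $\pi_L$ is hyperbolic, $L\cdot E_0(\pi)$ is purely transcendental over $L$. Hence $|\psi_L|\le n$, a contradiction.

Thus $\pi$ splits over $E$, and $|\psi|\le n$ over $F(q)$. For any $L/F$, it follows that $\pi_L$ is hyperbolic if and only if $|\psi_L|\le n$. By Proposition \ref{criterion}, $\delta_k(\psi)=e_k(\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
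Put $K=F(q)$ and $n=\dim\varphi$; we may assume that $n\ge1$. Choose $k\ge2$ with $2^{k-1}<\dim q\le2^k$. Then $n<2^{k-1}$.

The maps $e_j$ commute with residues. Applying Theorem \ref{unram} successively in degrees $0,\dots,k-1$, we find $\psi\in W(F)$ with $\psi_K\equiv\varphi\pmod{I^kK}$. By Lemma \ref{small}, $\psi$ is $(k-1,n)$-small. Clearly $\delta_k(\psi_K)$ exists. By Proposition \ref{narrow}, $\psi-y$ is $(k,n)$-small for some $y\in I^kF$.

Since $3n<2^{k+1}$, Theorem \ref{gap} gives a form $\varphi_0$ over $F$ with $\dim\varphi_0\le n$ and $\varphi_0\equiv\psi-y\pmod{I^{k+1}F}$. The form $\varphi\perp-(\varphi_0)_K$ lies in $I^kK$ and has dimension at most $2n<2^k$. So it is hyperbolic. After adding hyperbolic planes to $\varphi_0$, we obtain $\varphi\cong(\varphi_0)_K$.
\end{proof}

We end with two consequences. The first was deduced from Kahn's conjecture in \cite{Scully}.

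\begin{cor}
Let $\psi_j=(\psi_{F_j})_{\rm an}$ be the forms in the generic splitting tower of $\psi$. If $\dim\psi_{j-1}>2\dim\psi_j$, then $\psi_j$ descends to $F$.
\end{cor}

\begin{proof}
Write $\dim\psi_{j-1}=m+i$ and $\dim\psi_j=m-i=n$, where we may assume $n\ge1$. Then $m<3i$, so (Q2) shows that $m=2^{k-1}$ for some $k\ge2$. We have $3n<2^k$. By Theorem \ref{gap}, $\psi$ is congruent modulo $I^kF$ to a form of dimension at most $n$. By the Hauptsatz, this form becomes $\psi_j$ over $F_j$.
\end{proof}

\begin{cor}
Let $m\ge1$ and $\dim q\ge2^{m+1}-1$. If $\alpha\in H^m(F)$ becomes a symbol over $F(q)$, then $\alpha$ is a symbol.
\end{cor}

\begin{proof}
Write $\alpha_{F(q)}=e_m(\pi)$ with $\pi$ a Pfister form. A Pfister form is determined by its symbol, so $\pi$ is unramified by (Q4). Its pure part descends by Theorem \ref{main}. Hence $\pi$ comes from a form $\pi_0$ over $F$ of dimension $2^m$. By the injectivity in Theorem \ref{unram}, $\pi_0\in I^mF$ and $e_m(\pi_0)=\alpha$. So $\pi_0$ is similar to a Pfister form, and $\alpha$ is a symbol.
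\end{proof}

\begin{rem}
Lavrenov and Sechin show that Kahn's conjecture implies their Conjecture 7.13 in \cite{LS}, which describes the quadrics whose Morava motive has a nontrivial invertible summand. That conjecture, stated in characteristic $0$, therefore holds as well.
\end{rem}

\appendix

\section{Unramified cohomology of quadrics of large dimension}

The following statement was used above. Its injectivity part follows from \cite{OVV}, and the cases $m\le4$ are in \cite{KRS}. We need it in every degree, so we give a complete proof.

\begin{thm}\label{unram}
Let $m\ge1$ and $\dim q>2^m$. For $j\le m$, the restriction map sends $H^j(F)$ isomorphically onto the group of unramified classes in $H^j(F(q))$.
\end{thm}

The proof uses an instability property which depends only on the weight. Identities of this kind appear in the work of Guillou and Weibel \cite{GW}.

\begin{lem}\label{unstable}
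Let $\mathcal Y$ be a pointed motivic space and $y\in\Ht^{a,b}(\mathcal Y)$. If $c>b$, then $P^cy\in(\rho,\tau)\Ht^{*,*}(\mathcal Y)$.
\end{lem}

\begin{proof}
After simplicial suspension, we may assume that $a>2c$. It suffices to treat the universal class $y$ on the Eilenberg--Mac Lane space $\mathcal Y=K(\Z/2(b),a)$. Since $a\ge2b$, the motive of this space is a direct sum of shifted Tate motives; see \cite[\S3]{VEM} in characteristic $0$ and \cite[\S3]{HKO} in general. So $\Ht^{*,*}(\mathcal Y)$ is a product of shifted copies of $H^{*,*}(F)=H^*(F)[\tau]$, compatibly with field extensions.

The kernel of $H^*(F)\to H^*(F(\sqrt{-1}))$ is generated by $\rho$. Hence it suffices to prove that $\tau$ divides $P^cy$ when $\sqrt{-1}\in F$. The group $\Ht^{*,*}(\mathcal Y)$ has no $\tau$-torsion, so in each bidegree it embeds in \'etale cohomology.

Now $P^c$ commutes with $\tau$. By the Beilinson--Lichtenbaum theorem, it defines a natural operation on the group $H^a_{\text{\'et}}(-,\Z/2)$ of smooth simplicial schemes. By a theorem of Breen and Jardine (see \cite{GW}), these operations form the group $H^*(F)\otimes H^*_{\rm top}(K(\Z/2,a))$. Since $2c<a$, an operation raising the degree by $2c$ is determined by its value on the product of the $a$ generators of $H^1((B\Z/2)^a)$. The Cartan formula then shows that $P^c$ induces the \'etale square $\Sq^{2c}$.

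Finally, the cup-$i$ construction gives an operation $H^{a,b}\to H^{a+2c,2b}$ which also induces $\Sq^{2c}$ in \'etale cohomology \cite{GW}. Let $y'$ be its value on $y$. Then $P^cy=\tau^{c-b}y'$, because both sides have the same bidegree and the same \'etale class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unram}]
Let $X$ be the quadric of $q$, with its objects $\X$, $T$ and $A$. The extension $F(X\times X)/F(X)$ is purely transcendental. So both projections induce isomorphisms $H^0(X,\mathcal H^j)\to H^0(X\times X,\mathcal H^j)$, each inverse to the pull-back along the diagonal. Hence $H^0(\X,\mathcal H^j)$ is the group of unramified classes. By \eqref{reduced} and \eqref{exact}, it suffices to prove that
\[\Ht^{a,b}(T)=0\quad\text{for all }a\text{ and all }b<m.\]

Suppose not. Choose a nonzero $z\in\Ht^{a,b}(T)$ with $b$ minimal, and then $a$ minimal. Lemma \ref{theta} gives elements $\eta_j=\theta_{2^j}$ for $0\le j\le m$, and they kill $z$ by minimality.

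The class $y=Q_{m-1}\cdots Q_0z$ is killed by $Q_0,\dots,Q_{m-1}$. So \eqref{milnor} gives
\[Q_0P^{2^m-1}y\equiv Q_1P^{2^m-2}y\equiv Q_2P^{2^m-4}y\equiv\dots\equiv Q_my\pmod{\rho,\tau}.\]
The weight of $y$ is $b+2^m-1-m<2^m-1$. By Lemma \ref{unstable}, $P^{2^m-1}y$ lies in $(\rho,\tau)\Ht^{*,*}(T)$. This submodule equals $\rho\Ht^{*,*}(T)$, since $\tau=\rho\theta_1$, and it is stable under $Q_0$. Therefore $Q_my$ is a multiple of $\rho$.

By Lemma \ref{contract}, $z=\eta_0\cdots\eta_mQ_my$ lies in $\rho\Ht^{a-1,b-1}(T)$, which is zero by the choice of $b$. This is a contradiction.
\end{proof}

\end{document}
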